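\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\Log}{\mathsf{L}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\UL}{\mathsf{UL}}
\newcommand{\SC}{\mathsf{SC}}
\newcommand{\Cut}{\textsc{Cut}}
\newcommand{\Merge}{\textsc{Merge}}
\newcommand{\Fill}{\textsc{Fill}}

\title{Directed Reachability is in $\Log$ for Layered Planar Graphs\\ and in $\SC$ for All Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that reachability in directed layered planar graphs can be decided in deterministic logarithmic space. The best previous space bound for a polynomial time algorithm was $O(n^\epsilon)$ \cite{CT17}, and with no limit on time it was Savitch's $O(\log^2 n)$.

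We also show that reachability in arbitrary directed planar graphs can be decided in polynomial time and $O(\log^2 n)$ space, which places it in $\SC$. The best previous space bound in polynomial time was $\tilde O(\sqrt n)$ \cite{AKNW14}.
\end{abstract}

\section{Introduction}

The reachability problem asks whether a given graph has a path from a vertex $s$ to a vertex $t$. It is complete for $\NL$ on directed graphs, and Reingold proved that on undirected graphs it is in $\Log$ \cite{Rei08}. Directed planar graphs are the most studied intermediate case. For them the problem is in $\UL$ \cite{BTV09}, and it is not known to be $\NL$-complete.

Graph search decides reachability quickly but uses linear space. Savitch's algorithm uses $O(\log^2 n)$ space but superpolynomial time \cite{Sav70}. Whether reachability is in $\SC$, the class of problems solvable in polynomial time and polylogarithmic space at once, is a long-standing question \cite{Wig92}. For general graphs, the least space known to suffice in polynomial time is $n/2^{\Theta(\sqrt{\log n})}$ \cite{BBRS98}.

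More is known in the plane. Imai et al.\ gave a polynomial time algorithm for planar graphs that uses $O(n^{1/2+\epsilon})$ space \cite{INPVW13}, and Asano et al.\ reduced this to $\tilde O(\sqrt n)$ \cite{AKNW14}. For grid graphs, Ashida and Nakagawa obtained $\tilde O(n^{1/3})$ \cite{AN18}, and Jain and Tewari obtained $O(n^{1/4+\epsilon})$ \cite{JT23}. The starting point of this paper is the theorem of Chakraborty and Tewari that, for layered planar graphs, polynomial time and $O(n^\epsilon)$ space suffice for every $\epsilon>0$ \cite{CT17}.

Other work bounds the number of sources. Allender et al.\ put reachability in single-source planar acyclic graphs in $\Log$ \cite{ABCDR09}. Stolee and Vinodchandran handled $m$ sources in $O(\log n+\log^2 m)$ space \cite{SV12}. A layered graph can have linearly many sources, and to our knowledge no $o(\log^2 n)$ space algorithm was known even for layered grid graphs.

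\subsection*{Our Contribution}

Our first result brings the space bound of \cite{CT17} down to logarithmic. Polynomial running time is then automatic.

\begin{theorem}\label{thm:layered}
Reachability in directed layered planar graphs is in $\Log$. More generally, reachability is in $\Log$ for graphs given with an upward planar embedding.
\end{theorem}

Our second result removes the layering hypothesis and allows directed cycles.

\begin{theorem}\label{thm:planar}
Reachability in directed planar graphs can be decided by a deterministic algorithm that runs in polynomial time and $O(\log^2 n)$ space.
\end{theorem}

By the reduction of Kyn\v{c}l and Vysko\v{c}il \cite{KV10}, Theorem~\ref{thm:planar} extends to graphs embedded on any fixed surface. We do not prove the natural common strengthening of the two theorems, that all of planar reachability is in $\Log$. Our first algorithm depends on Lemma~\ref{lem:order}, which fails for general planar graphs.

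Both algorithms shrink the instance by a constant factor $O(\log n)$ times and never store an intermediate instance. For Theorem~\ref{thm:layered} we eliminate sources and sinks. We describe the graph by three permutations, which record its faces, its leftmost paths and its rightmost paths. Orders of this kind go back to Kameda \cite{Kam75}, and the angle count that controls them is due to Bertolazzi et al.\ \cite{BDLM94}. A constant fraction of the sources or sinks can always be removed by simple changes to the permutations. As in Reingold's algorithm, each round costs only $O(1)$ bits. To achieve this we compare names using memory that is already in use, following the idea of catalytic computation \cite{BC92,BCKLS14}.

For Theorem~\ref{thm:planar} we bundle edges into wires, each carrying a single number. We use two known ideas. Crossing paths can exchange their ends \cite{CT17,AN18,JT23}, and the reachable part of a directed path is described by one position \cite{Tho04,JT23}. The new step is that a disc with $b$ boundary wires can be replaced by $O(b)$ vertices of bounded degree, each evaluated with a bounded number of calls to the old ones. As in Nisan's proof that $\mathsf{RL}\subseteq\SC$ \cite{Nis94}, we store one hash function per round.

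Section~\ref{sec:prelim} collects definitions and tools. Section~\ref{sec:layered} proves Theorem~\ref{thm:layered} and Section~\ref{sec:planar} proves Theorem~\ref{thm:planar}. These two sections can be read independently.

\section{Preliminaries}\label{sec:prelim}

Space is measured on the work tape of a machine with read-only input, and logarithms are to base $2$. The resource bounds in both theorems are preserved by logspace reductions. Planar embeddings and undirected components can be computed in logspace \cite{AM04,Rei08}. Permutations are composed from right to left. To \emph{erase} some elements from a permutation is to delete them from its cycle notation.

\begin{definition}[Layered and Upward Graphs]
A directed graph is \emph{layered planar} if it is drawn without crossings, with its vertices on horizontal lines and every edge rising from one line to the next. A \emph{layered grid graph} is a subgraph of the square grid whose edges point north or east. An \emph{upward planar embedding} lists, at each vertex, the left-to-right orders of the incoming and of the outgoing edges in some planar drawing in which all edges rise monotonically.
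\end{definition}

Rotating a layered grid graph by $45^\circ$ gives an upward planar embedding. We use the following known results.

\begin{proposition}[\cite{ABCDR09}]\label{prop:reductions}
(a) Reachability in layered planar graphs reduces in logspace to reachability in layered grid graphs. (b) Reachability in planar graphs reduces in logspace to the case of an embedded planar graph in which $s$ and $t$ lie on a common face.
\end{proposition}

\begin{proposition}[\cite{LT80}]\label{prop:separator}
For every $\epsilon>0$ there is a $k$ such that every planar graph on $m$ vertices has a set of at most $\epsilon m$ vertices whose removal leaves components of size at most $k$.
\end{proposition}

\subsection{Comparing two names with a constant number of bits}

Our first algorithm has a register called the \emph{head}, which holds an $\ell$-bit name, and a \emph{shared tape} of $O(\ell)$ bits. A subroutine may use the shared tape, but it must restore the tape, and its result must not depend on the tape's contents. The other bits that a procedure keeps while it calls a subroutine are its \emph{private} bits. Between calls it may use $O(\ell)$ bits of scratch space. Equality in a closely related communication model was studied by Pyne, Sheffield and Wang \cite{PSW25}.

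\begin{lemma}\label{lem:equality}
Suppose that the head holds $u$, that one subroutine changes it to $v$, and that another changes it back. Then we can decide whether $u=v$ with $O(1)$ calls and $O(1)$ private bits, restoring the head and the shared tape.
\end{lemma}

\begin{proof}
Assume $\ell\ge2$. Write $u$ and $v$ in base $\ell$, as vectors of $k=\lceil \ell/\log\ell\rceil$ digits, and let $d=u-v$. Put $M=\ell^3$, so that $\langle d,d\rangle<M$. The shared tape holds $A\in\mathbb Z_M^k$, $B\in\mathbb Z_M$ and $E\in\{0,1\}^\ell$, which is $O(\ell)$ bits in all. Let $P$ be the program
\[
B\gets B-\langle A,d\rangle;\qquad A\gets A+d;\qquad B\gets B+\langle A,d\rangle;\qquad A\gets A-d .
\]
Each instruction is linear in $d$, so we can execute it in two halves, one with the head at $u$ and one with the head at $v$. The same holds for $P^{-1}$. The net effect of $P$ is to add $\langle d,d\rangle$ to $B$. So $u=v$ if and only if $P$ leaves $B$ unchanged.

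For $j=1,2,3$, let $B_j$ denote the $j$th base-$\ell$ digit of the current value of $B$. Run $P$, read the bit $E[B_j]$, and run $P^{-1}$. Flip $E[B_j]$. Again run $P$, read $E[B_j]$, and run $P^{-1}$. Flip $E[B_j]$ back. The two bits read differ exactly when $P$ leaves the $j$th digit unchanged.
\end{proof}

\section{Reachability in Layered Planar Graphs}\label{sec:layered}

By Proposition~\ref{prop:reductions}(a), it is enough to prove the second statement of Theorem~\ref{thm:layered}. We define an auxiliary structure in Section~\ref{sec:signature}, show how to shrink it in Section~\ref{sec:operations}, and give the algorithm in Section~\ref{sec:algo1}.

\subsection{The Auxiliary Permutations}\label{sec:signature}

A \emph{map} is a directed multigraph without loops or isolated vertices, together with left-to-right orders of the incoming and of the outgoing edges at each vertex. We place the edges counterclockwise around a vertex, first the incoming ones from left to right and then the outgoing ones from right to left. We require that this embeds each component in its own sphere. We also require that all vertices other than sources and sinks have degree at most $3$. A \emph{split} is a vertex with one incoming and two outgoing edges.

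A corner is \emph{flat} if it lies between an incoming and an outgoing edge. It is \emph{small} if it lies between neighbors in one of the left-to-right orders. Each source and each sink has one further corner, its \emph{tip}, which we denote by the same letter as the vertex. A corner that is not flat is a \emph{top} corner if its edges are incoming, and a \emph{bottom} corner otherwise.

Let $\chi(f)$ be the number of small corners of a face $f$ minus the number of its tips. A vertex of degree $d$ contributes $d-2$ to these counts. By Euler's formula, a component with $F$ faces therefore has
\begin{equation}\label{eq:euler}
\textstyle\sum_f\chi(f)=2F-4 .
\end{equation}
A map is \emph{upward} if in each component all faces but one have $\chi=2$. The remaining \emph{outer} face then has $\chi=-2$. Maps that come from upward planar drawings have this property \cite{BDLM94}.

We turn the input into an upward map in logspace. Attach a new source just below $s$ and a new sink just above $t$, and call them $s$ and $t$ from now on. Replace every vertex that has both incoming and outgoing edges by a binary tree collecting the former, followed by a binary tree distributing the latter. Drop isolated vertices. We call sources and sinks other than $s$ and $t$ \emph{free}.

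\begin{lemma}\label{lem:order}
An upward map is acyclic. If two internally disjoint directed paths go from $u$ to $v$, then the one that leaves $u$ on the left enters $v$ on the left.
\end{lemma}

\begin{proof}
Give small corners, flat corners and tips the angles $0$, $1$ and $2$. The angles at each vertex sum to $2$, and $\chi(f)$ is the sum of $1-\text{angle}$ over the corners of $f$. Let $Z$ be a simple undirected cycle and let $D$ be its side that avoids the outer face. Summing $\chi(f)=2$ over the faces in $D$ and using Euler's formula gives
\[
\textstyle\sum_{x\in Z}(1-\theta_x)=2,
\]
where $\theta_x$ is the total angle at $x$ inside $D$.

If $Z$ has one incoming and one outgoing edge at $x$, then $\theta_x=1$. So $Z$ is not a directed cycle. At any other vertex, $\theta_x=0$ if $D$ lies between the two edges in the left-to-right order, and $\theta_x=2$ if it does not. For the cycle formed by the two paths we get $\theta_u=\theta_v=0$. Thus $D$ is to the right of the path that leaves $u$ on the left, and this path enters $v$ on the left.
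\end{proof}

A face is \emph{active} if it contains a tip. An inactive face has $\chi=2$, so it has exactly one top corner and one bottom corner. The top and bottom corners of active faces are the \emph{active corners}. We define three permutations of them.

\paragraph{The permutation $\sigma$.} Walk along a face, keeping it on the left, and let $\sigma(c)$ be the first non-flat corner after $c$. Top and bottom corners alternate. The boundary from a bottom corner $c$ to $\sigma(c)$ is a directed path, which uses the leftmost incoming and the leftmost outgoing edge at each of its inner vertices.

\paragraph{The permutations $\lambda$ and $\rho$.} In each small active top corner $w$, imagine an extra incoming edge, its \emph{stub}. The \emph{left path} of $w$ starts with the stub and then takes leftmost outgoing edges until it reaches a sink. The \emph{right path} takes rightmost edges. We order the paths into a sink $z$ by following them backwards until they separate, and putting the left one first.

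The \emph{left list} of $z$ consists of the corners whose left path ends at $z$, in this order. If it is $w_1,\dots,w_k$, then $(z\ w_1\cdots w_k)$ is a cycle of $\lambda$. The \emph{right list} and $\rho$ are defined by right paths, again ordered from left to right. On bottom corners, $\lambda$ and $\rho$ are defined in the same way after reversing all edges.

\medskip
The \emph{signature} of the map consists of $\sigma,\lambda,\rho$ and the \emph{type} of each active corner: top or bottom, small or tip. There are two symmetries. Reversing all edges, and exchanging $s$ with $t$, inverts $\sigma$ and exchanges top with bottom. Exchanging left with right replaces $(\sigma,\lambda,\rho)$ by $(\sigma^{-1},\rho^{-1},\lambda^{-1})$.

A corner in both lists of a sink $z$ is \emph{common} to $z$. The sink is \emph{clean} if it has no common corner. It is \emph{reduced} if each incoming edge comes from a split or from a source of degree $1$, and no two consecutive incoming edges come from the same split.

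\begin{lemma}\label{lem:reduce}
An upward map can be changed into one in which all free sinks are reduced, without changing the signature or whether $s$ reaches $t$.
\end{lemma}

\begin{proof}
Replace each source of larger degree by a source of degree $1$ followed by a binary tree of splits. Then apply the following steps to the free sinks $z$ for as long as possible. If $u$ is not a source and $uz$ is its only outgoing edge, contract $uz$. If the two outgoing edges of a split are consecutive at $z$, then by Lemma~\ref{lem:order} they bound an inactive face, and we delete one of them.

These steps preserve the active corners, their order on each face, and $\chi$. They also preserve the order of forward paths. No backward path from an active corner uses an edge that is contracted or deleted.
\end{proof}

The algorithm never performs these changes. They serve only in the proofs.

\begin{lemma}\label{lem:common}
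Let $z$ be a reduced sink with incoming edges $e_1,\dots,e_k$ from left to right.
\begin{enumerate}
\item[(a)] If $z$ is not clean, then the last common corner in its left list is a corner at the vertex $z$ itself.
\item[(b)] If $z$ is clean and its component is not a single edge, then its small corners are inactive, and there is an $a\in\{0,\dots,k\}$ such that $e_1,\dots,e_a$ are right edges of splits and $e_{a+1},\dots,e_k$ are left edges of splits.
\end{enumerate}
\end{lemma}

\begin{proof}
Every small active corner at $z$ is common. The corner between $e_h$ and $e_{h+1}$ is active if one of these edges comes from a source, because its face then contains that source's tip. It is also active if $e_h$ is a left edge and $e_{h+1}$ is a right edge, because its face then has two bottom corners. This proves (b).

For (a), let $w$ be a common corner that is not at $z$. Its left path enters $z$ by a left edge $e_i$ of a split, and its right path enters by a right edge $e_j$. Apply Lemma~\ref{lem:order} from the last vertex that the two paths share before $z$. It gives $i<j$. So for some $h\ge i$, the edge $e_h$ is a left edge and $e_{h+1}$ is not. The corner between them is common, and it follows $w$ in the left list.
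\end{proof}

\subsection{Three Operations}\label{sec:operations}

Call a free sink or source \emph{short} if its two lists have total length at most $36$. We define three operations on signatures.

\paragraph{\Cut.} For each short sink $z$ that is not clean, let $w$ be the last common corner in its left list. Let $\tau$ be the product of the transpositions $(z\ w)$. Replace $(\sigma,\lambda,\rho)$ by $(\sigma\tau,\tau\lambda,\tau\rho)$, and make each $w$ a tip.

\paragraph{\Merge.} A \emph{link} is a small bottom corner $u$ such that $\sigma^{-1}(u)$ and $\sigma(u)$ are free sinks. The links form maximal chains $z_1,u_1,z_2,\dots,u_{k-1},z_k$ along faces. No chain closes up, because its face would have $\chi=0$. Let $\kappa$ be the product of the cycles $(z_1\cdots z_k)$. Replace $\lambda,\rho$ by $\kappa\lambda,\kappa\rho$. Then erase the links and $z_2,\dots,z_k$ from all three permutations.

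\paragraph{\Fill.} For a sink $z$, write
\[
y^-=\sigma^{-2}(z),\qquad p=\sigma^{-1}(z),\qquad q=\sigma(z),\qquad y^+=\sigma^2(z).
\]
Select $z$ if it is short and clean, $p$ is small, and $y^-$ is not a free sink. Then $p\neq q$, since otherwise the face would have $\chi=0$. Also, neither $y^-$ nor $y^+$ is selected. Let $\alpha$, $\beta$ and $\gamma$ be the products, over the selected sinks, of the transpositions $(z\ y^+)$, $(z\ y^-)$ and $(p\ q)$ respectively. Each is a product of disjoint transpositions. Replace $\lambda,\rho$ by $\lambda\alpha,\ \gamma\beta\rho\gamma$. Erase every selected $z$ and its $p$ from all three permutations. Finally, erase the corners of those cycles of $\sigma$ that no longer contain a tip.

\begin{lemma}\label{lem:operations}
Each operation turns the signature of an upward map into the signature of another upward map. The vertex $s$ reaches $t$ in the new map if and only if it does in the old one.
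\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reduce}, assume that the free sinks are reduced. We will only separate, identify or delete free sinks, and this does not affect paths from $s$ to $t$.

\medskip\noindent\Cut. By Lemma~\ref{lem:common}(a), the corner $w$ lies at $z$, say between $e_i$ and $e_{i+1}$. Separate the vertex into a sink $z$ with edges $e_1,\dots,e_i$ and a sink $w$ with the remaining edges. The successors of $z$ and $w$ under $\sigma$ are exchanged. In each list, the entries before $w$ stay with $z$ and the entries after $w$ go to the new sink. This is the stated change of signature.

If the two corners were on different faces $f$ and $f'$, these merge into a face with $\chi=\chi(f)+\chi(f')-2$, so the map stays upward. If they were on the same face, the component falls into two, each having one new face. All other faces are unchanged, and \eqref{eq:euler} shows that both components are upward. The cuts at different sinks do not interfere, so we can make them one after another.

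\medskip\noindent\Merge. For a link $u$, identify the sinks $z=\sigma^{-1}(u)$ and $z'=\sigma(u)$ across their face, putting the edges of $z$ to the left of those of $z'$. This cuts off an inactive face with bottom corner $u$. The rest of the face has one tip in place of $z,u,z'$, so its $\chi$ is unchanged. The lists of $z$ and $z'$ are concatenated. Doing this for all links gives the stated signature.

\medskip\noindent\Fill. First consider one selected sink $z$. Let $e_1,\dots,e_k$ and $a$ be as in Lemma~\ref{lem:common}(b). The tails $v_i$ of the edges $e_i$ are distinct, by Lemma~\ref{lem:order}. Put $d_0=p$ and $d_k=q$. For $0<i<k$, let $d_i$ be the bottom corner of the inactive face between $e_i$ and $e_{i+1}$. The small corner of $v_i$ is $d_{i-1}$ if $i\le a$, and $d_i$ if $i>a$.

Delete $z$. The $k$ faces around it are distinct, so they merge into one. The corners at $z$ disappear, and so do all the $d_i$ except $d_a$. We lose one tip and $2k-1$ small corners, while the $k-1$ inactive faces had $\chi=2$ each. So the new face has the same $\chi$ as the face that contained the tip $z$. Along it, $d_a$ replaces $p,z,q$. If $q$ is a tip then $a=k$, so in all cases $d_a$ has the type of $q$. We will give $d_a$ the name $q$.

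Let $Q$ be the boundary path from $d_a$ to $y^+$. It passes through $v_{a+1},\dots,v_k$ in this order and has the new face on its left. A left path that meets $Q$ after its first vertex therefore follows $Q$ to the end, and paths join $Q$ only from the right. The only left paths that change are those that entered $z$. One that used $e_i$ has $i>a$, and it now continues along $Q$ from $v_i$. It joins $Q$ no later than $v_i$, and after $v_{i-1}$ if $i>a+1$. If $a<k$, every other left path that uses the last edge of $Q$ joins after $v_k$. So the old left list of $z$ reappears, in the same order, directly after $y^+$ in $\lambda$. This includes the case where $y^+$ is a tip, since $Q$ then enters it by its leftmost edge. Passing to $\lambda\alpha$ and erasing $z$ has exactly this effect. Symmetrically, the right list of $z$ reappears directly before $y^-$ in $\rho$, which is the effect of passing to $\beta\rho$ and erasing $z$.

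Backward paths from active corners use no $e_i$, so they do not change. It remains to locate $d_a$. If $a<k$, the backward left path of the old corner $q$ runs down $Q$ to the vertex of $d_a$, and no such path joins it from the left on the way. So $d_a$ would have been a neighbor of $q$ in $\lambda$ had both been active, and it takes the place of $q$. If $a=k$ this is trivial. Symmetrically, $d_a$ takes the place of $p$ in $\rho$. This accounts for the conjugation by $\gamma$ and the erasure of $p$. If the new face has no tip, its two corners cease to be active.

Finally, we can delete the selected sinks one after another. No split has edges to two of them. Indeed, the face at its small corner would have two top corners and so be active. These corners would be the two tips, making one selected sink the $y^-$ of another. Hence deleting $z$ leaves every other selected sink reduced, with the same inactive faces at its small corners. That sink therefore remains clean, and its corners $y^-,p,q,y^+$ are unchanged. Erasing an element commutes with multiplying by a transposition of other elements, so the successive changes combine into the stated one.
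\end{proof}

Let $\Phi$ be the number of active corners in components with at least three tips. In any other component, the outer face has two tips and no small corner, and no other face is active. No operation increases $\Phi$. With the two symmetries, we have twelve operations in all.

\begin{lemma}\label{lem:progress1}
Some sequence of at most two of the twelve operations decreases $\Phi$ by at least $\Phi/240$.
\end{lemma}

\begin{proof}
Assume $\Phi>0$, and let the components counted by $\Phi$ contain $T\ge3$ tips. An active face with $j\ge1$ tips has at most $j+2\le 3j$ small corners. So there are at most $3T$ small active corners, $\Phi\le4T$, and all the lists together have length at most $6T$. At least $T-2\ge T/3$ of these tips are free, and hence at least $T/6$ are short. Reversing the edges if necessary, we have at least $T/12$ short sinks.

Apply \Cut. Each of these sinks either was clean or produces a new sink $w$ that is short and clean. Consider the resulting $T/12$ or more clean short sinks $z$. By Lemmas~\ref{lem:reduce} and~\ref{lem:common}(b), each belongs to at least one of five classes:
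\begin{itemize}
\item the component of $z$ now has only two tips;
\item $p$ is small and $y^-$ is a free sink, or the mirror image of this;
\item $p$ is small and $y^-$ is not a free sink, or the mirror image of this.
\end{itemize}
Some class has at least $T/60\ge\Phi/240$ members. Members of the first class have already stopped counting towards $\Phi$. For any other class, \Merge, \Fill\ or the mirror image of \Fill\ erases a distinct small corner for each member.
\end{proof}

\subsection{Description of the Algorithm}\label{sec:algo1}

Fix $R=O(\log n)$ large enough that, by Lemma~\ref{lem:progress1}, some sequence of at most $R$ operations makes $\Phi=0$. The algorithm tries every sequence of at most $R$ operations. It accepts if $\sigma(s)=t$ in one of the resulting signatures.

If $\sigma(s)=t$, then a face boundary contains a directed path from $s$ to $t$, so $s$ reaches $t$ in the input by Lemma~\ref{lem:operations}. Conversely, suppose that $s$ reaches $t$ and that $\Phi=0$. Then $s$ and $t$ are the only active corners of their component, and $\sigma(s)=t$. So the algorithm is correct.

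We now bound the space. Store the current sequence of operations, which takes $O(\log n)$ bits. The active corners of every signature are named by active corners of the initial map, so a name has $O(\log n)$ bits. For each $r$ we construct procedures for the $r$th signature. Given one of its corners in the head, they apply $\sigma^{\pm1}$, $\lambda^{\pm1}$ or $\rho^{\pm1}$ to the head, or report its type. For $r=0$ they run in scratch space, since they only have to follow faces and to follow and compare left or right paths.

Suppose we have such procedures for one signature. Call a test \emph{local} if it looks only at the corners reached from the head by words of bounded length in $\sigma^{\pm1},\lambda^{\pm1},\rho^{\pm1}$, and uses only their types, equalities between them, and whether they are $s$ or $t$. The inverse word returns the head to where it started. By Lemma~\ref{lem:equality}, a local test therefore needs only $O(1)$ private bits. Each operation consists of a bounded number of steps of the following kinds.
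\begin{itemize}
\item \emph{Applying $\tau,\alpha,\beta$ or $\gamma$, and updating types.} Short lists have bounded length. So a local test decides whether the head is moved, and if so by which bounded word.
\item \emph{Applying $\kappa^{\pm1}$.} A local test decides whether the head is on a chain and whether it is at an end. To apply $\kappa$, apply $\sigma^2$, except at the last sink of a chain, where we apply $\sigma^{-2}$ until we reach the first. The inverse is symmetric.
\item \emph{Erasing corners.} The corners to be erased are recognized by a local test. For the last step of \Fill\ the test is made in the intermediate signature, and it says that $c$ and $\sigma(c)$ are small and $\sigma^2(c)=c$. We apply the old permutation, or its inverse, until the head is on a corner that is retained.
\end{itemize}
The loops here may be long, but they need no counter. So every operation adds $O(1)$ bits to the recursion stack.

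The stack thus has $O(R)$ bits. The head, the shared tape, the scratch space and a counter for the current depth exist in one copy each and take $O(\log n)$ bits. This proves Theorem~\ref{thm:layered}.

\section{Reachability in Planar Graphs}\label{sec:planar}

We now prove Theorem~\ref{thm:planar}. Section~\ref{sec:network} defines the auxiliary network, Section~\ref{sec:splitting} shows how to replace a disc by a small network, and Section~\ref{sec:algo2} gives the algorithm.

\subsection{The Auxiliary Network}\label{sec:network}

A \emph{network} is a connected plane directed multigraph without loops. It has a \emph{root} $o$. Its other vertices are \emph{gates} and its edges are \emph{wires}. A wire of \emph{capacity} $c$ consists of $c$ parallel \emph{strands}, numbered $1,\dots,c$ from right to left as we look along the wire.

The ends of wires at a gate are its \emph{ports}, which are \emph{inputs} or \emph{outputs}. The corresponding ends of strands are \emph{entries} or \emph{exits}, and $(i,x)$ denotes strand $x$ at port $i$. We order ports, entries and exits counterclockwise. Strand numbers then decrease along an input and increase along an output.

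Each gate has a set of \emph{chords} $p\to q$ from entries to exits. Two chords \emph{cross} if their four ends are distinct and alternate in the cyclic order. We require the following.
\begin{enumerate}
\item[(G1)] If $(i,x)\to(j,y)$, $x'\ge x$ and $y'\le y$, then $(i,x')\to(j,y')$.
\item[(G2)] If $p\to q$ and $p'\to q'$ cross, then $p\to q'$ and $p'\to q$.
\end{enumerate}
By (G1), the gate is described by monotone functions $f_{ij}$. Here $f_{ij}(x)$ is the largest $y$ with $(i,x)\to(j,y)$, or $0$ if there is none, and $f_{ij}(0)=0$.

A \emph{route} is a sequence of strands in which consecutive ones are joined by chords. The root has no chords. It has one outgoing and one incoming wire, both of capacity $1$. The network \emph{accepts} if a route leads from the first to the second.

By Proposition~\ref{prop:reductions}(b), assume that $s$ and $t$ lie on a common face. Discard loops and restrict to the component of $s$, rejecting if it does not contain $t$. Replace each vertex of degree greater than $3$ by a directed cycle, keeping $s$ and $t$ on the common face. Put $o$ in that face, with a wire to $s$ and a wire from $t$. Give all wires capacity $1$ and all gates every possible chord. This network accepts exactly when $s$ reaches $t$.

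Let $X$ be a connected set of gates. A wire is \emph{internal} if both its ends are in $X$, and the ports of $X$ on other wires are \emph{external}. Define a permutation $\pi_X$ of the external ports as follows. Turn to the next port of the current gate. If that port is internal, cross its wire and repeat. The cycles of $\pi_X$ correspond to the faces of $X$ into which external wires lead. We call $X$ a \emph{disc} if $\pi_X$ is a single cycle. For example, the set of all gates is a disc.

For an external input $i$ and an external output $j$, let $R^X_{ij}(x)$ be the largest $y$ such that a route through $X$ joins $(i,x)$ to $(j,y)$, or $0$ if there is none. Define $T^X_{ij}$ in the same way, allowing only routes that use each internal wire at most once. The proof of the next lemma is the familiar Poincar\'e--Bendixson argument.

\begin{lemma}\label{lem:disc}
If $X$ is a disc, then $R^X=T^X$. Moreover, these functions describe a gate whose ports are the external ports in the order $\pi_X$.
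\end{lemma}

\begin{proof}
A simple closed curve surrounds $X$ and meets the external wires in the order $\pi_X$. Draw the gates as round discs with straight chords, and the wires as bands of strands. Routes through $X$ become curves whose ends lie on the surrounding curve. Two routes with alternating ends must meet. So they share a strand or have crossing chords, and in either case they can exchange their final parts. This gives (G2). Property (G1) is inherited from the first and last chords of a route.

Take a shortest route between a given entry and exit. It repeats no strand. By (G2), no two of its chords cross. So it is a simple curve $\Gamma$. Suppose that it uses an internal wire twice. Draw a segment across the band, and choose two crossings of $\Gamma$ that are adjacent on the segment, say $x$ and later $y$. The part of $\Gamma$ from $x$ to $y$ and the part of the segment between them form a Jordan curve. Since $\Gamma$ crosses the segment in the same direction both times, its part before $x$ and its part after $y$ lie on opposite sides of this curve. But both parts reach the surrounding curve, which the Jordan curve avoids. This is a contradiction.
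\end{proof}

\subsection{Splitting a Gate}\label{sec:splitting}

Consider a gate with ports $\mathbb Z_b$. Write $i\Rightarrow j$ if some chord goes from port $i$ to port $j$. By (G1), the first entry of $i$ then has a chord to the first exit of $j$. The relation $\Rightarrow$ inherits (G2).

Call $i\Rightarrow j$, and its chords, \emph{long} if $j\ne i\pm1$. Let $]i,j[$ be the set of ports strictly between $i$ and $j$ in counterclockwise order. A \emph{blocker} of $i\Rightarrow j$ is a pair $i'\Rightarrow j'$ with $i'\in{]j,i[}$ and $j'\in{]i,j[}$. A blocker is itself long.

\begin{lemma}\label{lem:blocker}
Suppose that there is a long pair and that every long pair has a blocker. Then inputs and outputs alternate, and $i\Rightarrow j$ for every input $i$ and every output $j$.
\end{lemma}

\begin{proof}
Let $i\Rightarrow j$ be long, and choose a blocker $i'\Rightarrow j'$ with $j'$ as soon after $i$ as possible. We claim that $j'=i+1$. Otherwise $i\Rightarrow j'$, which holds by (G2), is long. It has a blocker $i''\Rightarrow j''$, with $j''\in{]i,j'[}$. If $i''\in{]j,i[}$, this pair is a better blocker of $i\Rightarrow j$. If not, then $i''\in{]j',j[}$, so the pair crosses $i'\Rightarrow j'$, and $i'\Rightarrow j''$ is a better blocker. This proves the claim. Reversing all pairs shows in the same way that some blocker has $i'=j+1$.

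Choose $d\in\{2,\dots,b-2\}$ maximal such that some ports $h$ and $h+d$ are joined by a long pair, in either direction. By the previous paragraph, $h+1$ is of the opposite kind to $h$, and a long pair joins it to a port of $]h+d,h[$. By maximality that port is $h+d+1$. Going around the gate, we find that the ports alternate, that $d$ is odd, and that $i\Rightarrow i\pm d$ for every input $i$.

Replace $d$ by $b-d$ if necessary, so that $3\le d\le b/2$. If $i\Rightarrow j$ with $i+d\le j\le i+b-3$, then $j+2-d\Rightarrow j+2$ crosses it, and so $i\Rightarrow j+2$. Thus $i$ is joined to all outputs from $i+d$ to $i+b-1$. Symmetrically, it is joined to all outputs from $i+1$ to $i+b-d$.
\end{proof}

\begin{lemma}\label{lem:split}
A gate $g$ with $b$ ports can be replaced by a connected plane arrangement of at most $6b$ gates, each with at most $7$ ports, whose routes join exactly the entries and exits that $g$ joins by chords. For bounded $b$, the largest capacity grows by a bounded factor. The arrangement, and any one value of a function of a new gate, can then be computed with a bounded number of arithmetic operations and evaluations of the functions of $g$.
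\end{lemma}

\begin{proof}
If $b\le7$ we keep $g$. Otherwise there are two cases.

\medskip\noindent\emph{Case 1: some long pair $i\Rightarrow j$ has no blocker.} Let $I=\{i,\dots,j-1\}$ and $J=\{j,\dots,i-1\}$. Each has at least two ports, and no chord goes from $J$ to $I$. Let $a$ be the first entry of port $i$, and let $y_1,\dots,y_N$ be the exits of $J$ in order. Then $a\to y_1$.

For an entry $p$ of $I$, let $h(p)$ be the largest $z$ with $p\to y_z$, or $0$ if there is none. Then
\begin{equation}\label{eq:chain}
p\to y_z\quad\Longleftrightarrow\quad z\le h(p)\ \text{ and }\ a\to y_z .
\end{equation}
The forward direction holds because $p\to y_z$ crosses or shares an end with $a\to y_1$. The converse holds because $a\to y_z$ crosses or shares an end with $p\to y_{h(p)}$.

Let $\bar h(z)$ be the maximum of $z$ and of all $u$ such that $p'\to y_u$ for some entry $p'$ of $J$ that precedes $y_z$. This function is monotone. We need three facts.
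\begin{enumerate}
\item[(i)] If $p$ precedes $p'$ in $I$ and $h(p)\ge1$, then $h(p)\ge h(p')$.
\item[(ii)] If $h(p)\ge1$, then $\bar h(h(p))=h(p)$.
\item[(iii)] If an entry $p'$ of $J$ precedes $y_{\bar h(z)}$ and $p'\to y_u$, then $u\le\bar h(z)$.
\end{enumerate}
A counterexample to (i) or (ii) would give a chord crossing $p\to y_{h(p)}$, and (G2) would then contradict the maximality of $h(p)$. Fact (iii) is the definition of $\bar h$ if $p'$ precedes $y_z$. Otherwise $\bar h(z)>z$, and a counterexample would cross the chord that attains $\bar h(z)$, contradicting its maximality.

Replace $g$ by a gate $g_I$ with the ports $I$ and a gate $g_J$ with the ports $J$, joined by a wire from $g_I$ to $g_J$ with strands $w_1,\dots,w_N$. Keep the chords within $I$ and within $J$. Add the chords
\[
p\to w_z\quad\text{for } z\le h(p),\qquad\qquad w_z\to y_u\quad\text{for } u\le\bar h(z)\text{ with } a\to y_u .
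\]
By \eqref{eq:chain} and (ii), the routes are as required. Property (G1) is immediate, and we check (G2).

In $g_I$, two new chords $p\to w_z$ and $p'\to w_{z'}$ cross when $p$ precedes $p'$ and $z<z'$, and then (i) gives both exchanged chords. If $p\to w_z$ crosses an old chord $p'\to q'$, then so does $p\to y_{h(p)}$ in $g$. Hence $p\to q'$ and $h(p')\ge h(p)\ge z$.

In $g_J$, two new chords $w_z\to y_u$ and $w_{z'}\to y_{u'}$ cross when $z>z'$ and $u<u'$, and then both exchanged chords exist because $\bar h$ is monotone. If $w_z\to y_u$ crosses an old chord $p'\to y_{u'}$, then so does $a\to y_u$ in $g$. Hence $p'\to y_u$ and $a\to y_{u'}$. Also $u'\le\bar h(z)$, either because $u'<u$ or by (iii). So $w_z\to y_{u'}$.

By (G1), a value of $h$ or $\bar h$ is determined by one evaluation for each pair of ports.

\medskip\noindent\emph{Case 2: every long pair has a blocker.} Let $A$ and $B$ be the sets of entries and of exits that have a long chord. We claim that $p\to q$ for all $p\in A$ and $q\in B$. If these sets are nonempty, then Lemma~\ref{lem:blocker} applies. Writing $a_i$ for the first entry of input $i$ and $b_j$ for the first exit of output $j$, we have $a_i\to b_j$ for all $i$ and $j$. A long chord has an input and an output on each side. So (G1) and (G2) give $p\to b_j$ for every output $j$, and $a_i\to q$ for every input $i$. Since $b\ge8$, one of the arcs between the ports of $p$ and $q$ contains at least three ports. We can therefore choose $i$ and $j$ so that $p\to b_j$ and $a_i\to q$ cross. This proves the claim.

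Build an outer ring of gates $g_i$, one carrying each port $i$. Inside it put a directed cycle of $b$ gates, with wires of capacity $1$ and all possible chords. Join each $g_i$ to its own gate of the cycle by a \emph{spoke} of capacity $1$, directed inwards if $i$ is an input and outwards otherwise. Whenever an input $i$ is adjacent to an output $j$, add a wire from $g_i$ to $g_j$ with the capacity of port $j$.

For an input $i$, the gate $g_i$ sends $x$ to $f_{ij}(x)$ on the wire to a neighbor $g_j$. It has a chord from $(i,x)$ to the spoke when $(i,x)\in A$. This gate is a restriction of $g$, in which the spoke stands for $b_j$ for a nonadjacent output $j$, or has no chords if $A$ is empty. So it satisfies (G1) and (G2).

For an output $j$, property (G2) in $g$ implies that the nonzero values $f_{ij}(x)$ do not increase as the entry $(i,x)$ moves counterclockwise from port $j$. Conversely, for a gate with one output this condition and (G1) imply (G2). Let $\mu$ be the largest value of $f_{j-1,j}$, or $0$ if $j-1$ is not an input. Let $\nu$ be the number of exits of port $j$ in $B$, which is the largest value of $f_{ij}$ for any nonadjacent input $i$. Then $\nu=0$ or $\nu\ge\mu$, and every nonzero value of $f_{j+1,j}$ is at least $\max(\nu,\mu)$. Let $g_j$ send a strand $z\ge1$ from $g_{j+1}$ to $\max(z,\nu,\mu)$, the spoke to $\nu$, and a strand $z$ from $g_{j-1}$ to $\min(z,\mu)$. This gate satisfies (G1) and (G2).

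The ring wires reproduce exactly the chords between adjacent ports. The inner cycle joins exactly the pairs in $A\times B$, which are chords and include all the long ones. So the routes are as required. We have used $2b$ gates with at most four ports each.

\medskip
Now apply Case 1 for as long as it applies to a gate with at least $8$ ports. Each application gives two smaller gates with at least three ports each, and it preserves the sum of $(\text{number of ports}-2)$. The resulting gates therefore have at most $3b$ ports in total. Apply Case 2 to those that still have at least $8$ ports. This leaves at most $6b$ gates. The number of steps is bounded in terms of $b$, which gives the claims about capacities and evaluations.
\end{proof}

\subsection{Description of the Algorithm}\label{sec:algo2}

Lemmas~\ref{lem:disc} and~\ref{lem:split} shrink any disc that has few external ports for its size. A long thin tube need not contain such a disc, so we also allow gates to be grouped without being replaced. Let $k$ be given by Proposition~\ref{prop:separator} for $\epsilon=1/700$, and set
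\[
\Delta=7k,\qquad \eta=\frac1{100\Delta},\qquad K=\frac{4\Delta}{\eta}.
\]

A \emph{state} is a network whose gates are partitioned into \emph{nodes}. A node is either a single gate with at most $7$ ports, or a \emph{box}, which is a connected set of gates that is not a disc and has at most $\Delta$ external ports. Each node $X$ comes with its permutation $\pi_X$ and with monotone functions $F^X_{ij}$ such that
\begin{equation}\label{eq:sandwich}
T^X_{ij}\le F^X_{ij}\le R^X_{ij}.
\end{equation}
Contracting the nodes and dropping their internal wires gives a connected planar multigraph $H$ of degree at most $\Delta$, which contains $o$. The external wires of a box lead into at least two of its faces, so every box is a cut vertex of $H$.

Let $S$ be a connected set of nodes with union $X$, and let $d(S)$ be the number of its external ports. We can compute $\pi_X$ from the permutations of the nodes of $S$. To define $F^X_{ij}$, consider all walks through $S$ from $i$ to $j$ that use each wire between nodes at most once. Compose the functions of the nodes along each walk, and take the maximum. Then \eqref{eq:sandwich} holds for $X$. If $|S|$ is bounded, a value of $F^X$ costs a bounded number of evaluations.

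Give a single gate weight $1$, and a box of degree $d$ weight $6d$. Call $S$ \emph{reducible} if $|S|\le K$, $d(S)\le\Delta$, and the weight of $S$ exceeds $6d(S)$. We \emph{reduce} $S$ as follows. If $X$ is not a disc, we make it a box. If $X$ is a disc, then by Lemma~\ref{lem:disc} the functions $F^X$ describe a gate equivalent to $X$, and we replace $X$ by the gates of Lemma~\ref{lem:split}. Either way, we obtain a state of smaller weight whose network accepts exactly when the old one does. Disjoint sets can be reduced simultaneously.

The next lemma shows that there are many reducible sets. Its second case resembles parallel tree contraction \cite{MR85}.

\begin{lemma}\label{lem:progress2}
A state with $m\ge50$ nodes has $\Omega(m)$ reducible sets.
\end{lemma}

\begin{proof}
Suppose first that there are at most $\eta m$ boxes. Remove the boxes and $o$ from $H$. What remains is planar and has degree at most $7$. By the choice of $k$, deleting at most $m/100$ wires breaks it into components $S$ of size at most $k$. Each has $d(S)\le\Delta$, and
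\[
\textstyle\sum_S d(S)\le 2m/100+\Delta\eta m+2=0.03m+2 .
\]
Hence $\sum_S(|S|-6d(S))\ge0.99m-0.18m-12\ge m/2$. Each term is at most $k$, so at least $m/(2k)$ components are reducible.

Suppose now that there are more than $\eta m$ boxes. For a box $v$, let $D(v)$ consist of $v$ and the nodes that $v$ separates from $o$ in $H$. Since $v$ is a cut vertex, $|D(v)|\ge2$. Any two of these sets are nested or disjoint, so they arrange the boxes in a forest. Let $a(v)\in\{1,\dots,\Delta\}$ be the number of wires with exactly one end in $D(v)$. All of them are incident with $v$.

Call $v$ \emph{good} if it is a leaf of the forest, or if it has exactly one child $u$ and $a(v)\le a(u)$. From any box, fewer than $\Delta$ steps down the forest lead to a box that is good or has at least two children. There are fewer boxes with at least two children than there are leaves. So at least $\eta m/(2\Delta)$ boxes are good.

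For a good leaf $v$, put $S=D(v)$. Then $d(S)\le\deg v$, and the weight of $S$ exceeds $6\deg v$. For a good box $v$ with child $u$, put $S=(D(v)\setminus D(u))\cup\{u\}$. Then
\[
d(S)=a(v)+\deg u-a(u)\le\deg u,
\]
and the weight of $S$ exceeds $6\deg u$. In both cases $S$ is connected, so it is reducible if $|S|\le K$. The sets $S$, with the child $u$ removed where there is one, are disjoint. So at most $m/K$ of them are too large, which leaves at least $\eta m/(4\Delta)$ reducible sets.
\end{proof}

\paragraph{One round.} Nodes will have names of $O(\log n)$ bits, and hence so will reducible sets. Each reducible set meets at most $\Lambda$ others, for a constant $\Lambda\ge1$. We choose disjoint ones as in Luby's algorithm \cite{Lub86}. Take a pairwise independent family of hash functions on the names of sets, with seeds of $O(\log n)$ bits and a range whose size is a power of two in $[2\Lambda,4\Lambda)$. Choose $S$ if it hashes to $0$ and no other reducible set that meets it does.

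For a random seed, each reducible set is chosen with probability at least $1/(8\Lambda)$. We use the seed that chooses the most sets, and we reduce all the chosen sets. The total weight is at most $6\Delta m$, so by Lemma~\ref{lem:progress2} it falls by a constant factor. After $R=O(\log n)$ rounds, fewer than $50$ nodes remain.

The set $X$ of all gates is a disc. By Lemma~\ref{lem:disc} and \eqref{eq:sandwich}, the network accepts if and only if $F^X(1)=1$, where $F^X$ is the function from the root's outgoing wire to its incoming wire. We compute this value from the remaining nodes and answer accordingly.

\paragraph{Time and space.} A new node is named by the least name in the set that produced it, followed by an index of $O(1)$ bits. Other nodes append a fixed symbol to their names. Capacities grow by a bounded factor in each round. So names and strand numbers have $O(\log n)$ bits throughout.

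We store only the seeds, and we access the state after round $r$ through two kinds of query. The first asks whether a name belongs to a node, and if so for its kind, its ports with their capacities and other ends, and its permutation. The second asks for a value $F^X_{ij}(x)$. Whether a set is chosen depends only on the seed and on a neighborhood of bounded size in $H$. By Lemma~\ref{lem:split}, a query about round $r$ can therefore be answered with at most $C$ queries about round $r-1$, for a constant $C$. Apart from these queries it takes $O(\log n)$ space and polynomial time. The time $\mathcal T(r)$ and space $\mathcal S(r)$ of a query thus satisfy
\[
\mathcal T(r)\le C\,\mathcal T(r-1)+n^{O(1)},\qquad \mathcal S(r)\le\mathcal S(r-1)+O(\log n).
\]
Hence $\mathcal T(R)=n^{O(1)}$ and $\mathcal S(R)=O(\log^2 n)$.

We find the seeds in order. For each round we try all polynomially many seeds, and for each seed we count the chosen sets by running through all polynomially many names. This takes polynomially many queries, and the stored seeds occupy $O(\log^2 n)$ bits. This proves Theorem~\ref{thm:planar}.

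\begin{thebibliography}{ABCDR09}

\bibitem[ABCDR09]{ABCDR09} E.~Allender, D.~A.~M. Barrington, T.~Chakraborty, S.~Datta, and S.~Roy. Planar and grid graph reachability problems. \emph{Theory of Computing Systems}, 45(4):675--723, 2009.

\bibitem[AKNW14]{AKNW14} T.~Asano, D.~Kirkpatrick, K.~Nakagawa, and O.~Watanabe. $\tilde O(\sqrt n)$-space and polynomial-time algorithm for planar directed graph reachability. In \emph{MFCS}, 2014.

\bibitem[AM04]{AM04} E.~Allender and M.~Mahajan. The complexity of planarity testing. \emph{Information and Computation}, 189(1):117--134, 2004.

\bibitem[AN18]{AN18} R.~Ashida and K.~Nakagawa. $\tilde O(n^{1/3})$-space algorithm for the grid graph reachability problem. In \emph{SoCG}, 2018.

\bibitem[BBRS98]{BBRS98} G.~Barnes, J.~F. Buss, W.~L. Ruzzo, and B.~Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. \emph{SIAM Journal on Computing}, 27(5):1273--1282, 1998.

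\bibitem[BC92]{BC92} M.~Ben-Or and R.~Cleve. Computing algebraic formulas using a constant number of registers. \emph{SIAM Journal on Computing}, 21(1):54--58, 1992.

\bibitem[BCKLS14]{BCKLS14} H.~Buhrman, R.~Cleve, M.~Kouck\'y, B.~Loff, and F.~Speelman. Computing with a full memory: catalytic space. In \emph{STOC}, pages 857--866, 2014.

\bibitem[BDLM94]{BDLM94} P.~Bertolazzi, G.~Di~Battista, G.~Liotta, and C.~Mannino. Upward drawings of triconnected digraphs. \emph{Algorithmica}, 12(6):476--497, 1994.

\bibitem[BTV09]{BTV09} C.~Bourke, R.~Tewari, and N.~V. Vinodchandran. Directed planar reachability is in unambiguous log-space. \emph{ACM Transactions on Computation Theory}, 1(1), 2009.

\bibitem[CT17]{CT17} D.~Chakraborty and R.~Tewari. An $O(n^\epsilon)$ space and polynomial time algorithm for reachability in directed layered planar graphs. \emph{ACM Transactions on Computation Theory}, 9(4), Article 19, 2017. arXiv:1501.05828.

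\bibitem[INPVW13]{INPVW13} T.~Imai, K.~Nakagawa, A.~Pavan, N.~V. Vinodchandran, and O.~Watanabe. An $O(n^{1/2+\epsilon})$-space and polynomial-time algorithm for directed planar reachability. In \emph{CCC}, pages 277--286, 2013.

\bibitem[JT23]{JT23} R.~Jain and R.~Tewari. On solving reachability in grid digraphs using a pseudoseparator. \emph{Theory of Computing}, 19(2), 2023.

\bibitem[Kam75]{Kam75} T.~Kameda. On the vector representation of the reachability in planar directed graphs. \emph{Information Processing Letters}, 3(3):75--77, 1975.

\bibitem[KV10]{KV10} J.~Kyn\v{c}l and T.~Vysko\v{c}il. Logspace reduction of directed reachability for bounded genus graphs to the planar case. \emph{ACM Transactions on Computation Theory}, 1(3), 2010.

\bibitem[LT80]{LT80} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM Journal on Computing}, 9(3):615--627, 1980.

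\bibitem[Lub86]{Lub86} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM Journal on Computing}, 15(4):1036--1053, 1986.

\bibitem[MR85]{MR85} G.~L. Miller and J.~H. Reif. Parallel tree contraction and its application. In \emph{FOCS}, pages 478--489, 1985.

\bibitem[Nis94]{Nis94} N.~Nisan. $\mathsf{RL}\subseteq\mathsf{SC}$. \emph{Computational Complexity}, 4:1--11, 1994.

\bibitem[PSW25]{PSW25} E.~Pyne, N.~S. Sheffield, and W.~Wang. Catalytic communication. In \emph{ITCS}, 2025.

\bibitem[Rei08]{Rei08} O.~Reingold. Undirected connectivity in log-space. \emph{Journal of the ACM}, 55(4), 2008.

\bibitem[Sav70]{Sav70} W.~J. Savitch. Relationships between nondeterministic and deterministic tape complexities. \emph{Journal of Computer and System Sciences}, 4:177--192, 1970.

\bibitem[SV12]{SV12} D.~Stolee and N.~V. Vinodchandran. Space-efficient algorithms for reachability in surface-embedded graphs. In \emph{CCC}, 2012. ECCC TR10-154.

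\bibitem[Tho04]{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{Journal of the ACM}, 51(6):993--1024, 2004.

\bibitem[Wig92]{Wig92} A.~Wigderson. The complexity of graph connectivity. In \emph{MFCS}, pages 112--132, 1992.

\end{thebibliography}

\end{document}
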